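\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bP{{\mathbb P}}
\def\cF{{\mathscr F}}
\def\cJ{{\mathscr J}}
\def\cN{{\mathscr N}}
\def\cO{{\mathscr O}}
\def\cU{{\mathscr U}}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Fact}[theorem]{Fact}

\begin{document}

\title[Algebraic points on leaves of foliations]{Algebraic points on leaves of foliations: finiteness and Liouville inequalities}
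\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an algebraic foliation, of any rank, on a projective variety over a number field. We prove that a leaf which is uniformized by a map of finite order contains, outside its algebraic curves, only finitely many algebraic points of bounded degree. Bombieri's theorem only confines these points to a hypersurface. For invariant foliations of commutative groups, our result gives W\"ustholz's analytic subgroup theorem. We also prove a Liouville inequality for compact pieces of arbitrary leaves. It implies that a piece of dimension $m$ contains $O((\log H)^m)$ rational points of height at most $H$ outside the algebraic curves of the leaf. Both results come from an interpolation theorem which holds for every foliation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Liouville inequality bounds a non zero algebraic number from below in terms of its degree and its height. In \cite{G1} Gasbarri looks for substitutes of it at transcendental points, which should play the role of zero lemmas, and he uses them to count rational points. Let $f$ be an analytic map from the unit disk $\Delta_1$ to a projective variety. Let $C_r(f,T)$ be the number of $z$ such that $|z|<r$ and $f(z)$ is a rational point of logarithmic height at most $T$. For a general $f$ with transcendental image one only has the bound $C_r(f,T)\ll\exp(\epsilon T)$ of Bombieri and Pila \cite{BP}. Gasbarri shows that the growth is polynomial in $T$ if the disk meets a point with good diophantine properties (a point of type $S_a$).

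Most analytic varieties of transcendence theory are leaves of algebraic foliations. We show here that much more is true for leaves, in every dimension and with no diophantine hypothesis.

Let $X\subset\bP^M$ be a smooth projective variety of dimension $N$ over a number field $K\subset\C$. Let $\cF$ be a foliation of rank $w$, defined over $K$ and regular on a dense open set $X^0$. We denote by $\Alg(\cF)$ the set of points of $X^0(\C)$ which lie on an algebraic curve tangent to $\cF$. Such a curve may carry many rational points, so this set has to be removed, as in the theorem of Pila and Wilkie \cite{PW}.

Our first result is a finiteness theorem.

\begin{theorem}\label{introfinite} (cf. Theorem \ref{finite})
Let $f=[f_0:\dots:f_M]$ be a meromorphic map from $\C^w$ to $X$, where the $f_i$ are entire and $\log^+|f_i(z)|\ll(1+|z|)^\rho$ with $\rho\geq1$. For every $D$, only finitely many $z\in\C^w$ have the following properties:

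a) the $f_i$ do not all vanish at $z$, and $f$ maps a neighbourhood of $z$ biholomorphically onto an open subset of a leaf;

b) $f(z)$ is algebraic of degree at most $D$ over $K$, and $f(z)\notin\Alg(\cF)$.

The number of the corresponding points $f(z)$ is at most
$$2\,w!\,\bigl(8N3^N\rho D[K:\Q]\bigr)^w.$$
\end{theorem}

For $w=1$ this is the Schneider--Lang theorem, up to the constant. For $w>1$, Bombieri \cite{Bo} proved that, when the leaf is not algebraic, the points $z$ with $f(z)\in X(K)$ lie on an algebraic hypersurface of $\C^w$. His theorem cannot in general be applied again to this hypersurface, because nothing says that its image has algebraic jets at the points under study.

This is the same difficulty which separates the Schneider--Lang theorem from the theorems of Baker \cite{Ba} and W\"ustholz \cite{Wu}. Indeed the analytic subgroup theorem follows from Theorem \ref{introfinite} in a few lines (Corollary \ref{ast}). Thus Theorem \ref{introfinite} is an analytic subgroup theorem in which no group is needed. In section \ref{secfinite} the space $\C^w$ is replaced by any smooth affine variety. The exponent of $\rho$ is the best possible.

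Our second result makes no assumption on the global geometry of the leaf. It is a Liouville inequality for the distance to the leaf, with a controlled number of exceptions.

\begin{theorem}\label{introcount} (cf. Theorem \ref{count})
Let $Z_0$ be a compact piece of an analytic subset of dimension $m\geq1$ of a leaf. There is a constant $A$ such that, for all $D,T\geq1$, the inequality
$$\log\dist(p,Z_0)>-(2DT)^A$$
holds for all algebraic points $p\in X^0\setminus\Alg(\cF)$ of degree at most $D$ and height at most $T$, with at most
$$A\,\bigl(D(T+\log D)\bigr)^m$$
exceptions.
\end{theorem}

In particular we get a counting theorem of the kind conjectured by Wilkie, with an exponent equal to the dimension. For disks the growth is linear.

\begin{corollary}\label{introdisk} (cf. Corollary \ref{disk})
Suppose that $\cF$ has rank one. Let $f:\Delta_1\to X^0(\C)$ be an analytic map tangent to $\cF$ whose image is not contained in an algebraic curve. Then $C_r(f,T)=O(T)$ for every $r<1$.
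\end{corollary}

Both theorems rest on the following geometric statement, which takes the place of a zero lemma.

\begin{theorem}\label{introinterp} (cf. Theorem \ref{interp})
There is a constant $B$, depending only on $X$ and $\cF$, with the following property. Take $q$ distinct points of $X^0(\C)\setminus\Alg(\cF)$ and positive integers $\lambda,k,d$ with
$$k\geq(Bq\lambda^N)^{3^N},\qquad d\geq Nk/\lambda+B.$$
Then the Taylor coefficients of order less than $k$ of a form of degree $d$, along the leaves through these points, can be prescribed arbitrarily.
\end{theorem}

Two features are used. The order $k$ may be a fixed power of the number of points, and this gives Theorem \ref{introcount}. The degree may be smaller than $k$ by a fixed power of $k$, and this gives Theorem \ref{introfinite}. The main step is a bound for the contact of an algebraic curve with the leaves (Theorem \ref{curves}). It is proved by a descent along subvarieties which contain the curve, with an order of truncation which grows at each step.

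We close with a word on earlier work. Gasbarri \cite{G2} extended Bombieri's theorem to parabolic K\"ahler manifolds; for an affine source the conclusion is again that the points are not Zariski dense in it. Polynomial bounds for the number of points of bounded height on trajectories were obtained, under various hypotheses, by Binyamini \cite{Bi1} and Gasbarri \cite{G3}. Binyamini \cite{Bi2} obtained bounds polynomial in $D$ and $T$ for foliations of any rank, and Wilkie's conjecture itself is proved in \cite{BNZ}. To our knowledge, neither the finiteness in higher rank nor the exponent $m$ was known for general foliations. The recently announced results on periods \cite{O2} concern systems of geometric origin, which we do not assume.

Several ideas are borrowed. Interpolation estimates on algebraic groups go back to Masser \cite{Ma}. Fischler and Nakamaye \cite{FN} derive them from positivity on a blow up, and the passage from an inequality on curves to interpolation is also used, for logarithmic curves, in \cite{O1}. The joint use of vanishing theorems and of Skoda's theorem comes from Ein and Lazarsfeld \cite{EL}. The transcendence arguments use Laurent's interpolation determinants \cite{La}, with which Baker's theorem is proved in \cite{Wa}.

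Our results have some limits. Unlike \cite{Bi2}, we require all the coordinates of a point to be algebraic, so we do not treat projections of leaves. Theorem \ref{introfinite} says nothing about the points of $\Alg(\cF)$. We do not know whether the exponent $m$ of Theorem \ref{introcount} can be lowered.

\section{Notations and basic facts}

\subsection{Foliations and heights}

We keep the notation of the introduction. The variety $X$ is geometrically irreducible, and $\cF$ is an involutive subbundle of rank $w$ of the tangent bundle of $X^0$, with $1\leq w<N$. Curves and subvarieties are closed, irreducible and defined over $\C$. The degree of an algebraic point $p$ is $[K(p):K]$, and $h(p)$ is its absolute logarithmic Weil height in $\bP^M$. Distances are taken in the Fubini--Study metric. Leaves carry their topology of complex manifolds.

Near a point $p\in X^0(\C)$ the leaves are the fibres of a holomorphic submersion $y=(y_1,\dots,y_{N-w})$ with $y(p)=0$. The germ $\{y=0\}$ is the \emph{plaque} of $p$. We put
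$$\fa_{p,k}=\fm_p^k+(y_1,\dots,y_{N-w}).$$
This is the ideal of functions which vanish to order $k$ at $p$ along the plaque. It contains a power of $\fm_p$, so it defines an algebraic ideal sheaf on $X_\C$.

\begin{Fact}\label{tangent}
For a subvariety $Z$ of positive dimension which meets $X^0$, the following are equivalent:

a) the tangent space of $Z$ lies in $\cF$ at each smooth point of $Z\cap X^0$;

b) one analytic branch of $Z$ at one point of $X^0$ lies in the plaque;

c) every analytic branch of $Z$ at every point of $X^0$ lies in the plaque.
\end{Fact}

Indeed b) implies a) because a branch is Zariski dense in $Z$, and a) implies c) because $dy$ vanishes on the smooth part of a branch. We call such a $Z$ \emph{tangent}. By c), a curve which meets $X^0$ and lies in a tangent variety is tangent. The set $\Alg(\cF)$ is the intersection of $X^0(\C)$ with the union of the tangent curves. It is stable under the automorphisms of $\C$ over $K$.

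\subsection{Charts}\label{charts}

A \emph{chart} is an open set $\cU=\{\sigma\neq0\}\subset X^0$, where $\sigma$ is a form over $K$ of degree $c\geq1$, together with regular functions $x_1,\dots,x_w$ on $\cU$, defined over $K$, whose differentials give a basis of $\cF^\vee$. Every finite subset of $X^0(\C)$ lies in a chart. To see this, take for the $x_i$ ratios of general linear forms, and for $\sigma$ a form which vanishes on the bad locus and at none of the given points.

Let $\xi_1,\dots,\xi_w$ be the dual basis of $\cF$. The $x_i$ are local coordinates on every leaf and $\xi_i=\partial/\partial x_i$ there. So the $\xi_i$ commute, and the numbers $\xi^\alpha\varphi(p)/\alpha!$ are the Taylor coefficients of a function $\varphi$ along the plaque of $p$.

We write $t=(t_j)$ for the family of the monomials of degree $c$ divided by $\sigma$. It generates the $K$--algebra $\cO(\cU)$, and the affine height of $t(p)$ is at most $c\,h(p)+O(1)$.

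\subsection{Tools from algebraic geometry and linear algebra}

We use two classical theorems, for which we refer to \cite[Theorems 4.3.1 and 9.6.21]{Lz}.

\begin{itemize}
\item (Kawamata--Viehweg) If $L$ is a nef and big divisor on a smooth complex projective variety $X'$, then $H^1(X',\cO(K_{X'}+L))=0$.
\item (Skoda) Let $\fa$ be a non zero ideal sheaf on $X_\C$ and let $\varpi:X'\to X_\C$ be a log resolution, with $\fa\cO_{X'}=\cO(-E)$. Then the multiplier ideal $\cJ(\fa^N)=\varpi_*\cO(K_{X'/X}-NE)$ is contained in $\fa$.
\end{itemize}

\begin{lemma}\label{det}
Let $A_0,A_1$ be complex $\nu\times\nu$ matrices with entries bounded by $\Lambda$ and $\epsilon\Lambda$ respectively, where $0<\epsilon\leq1$. If $A_0$ has rank at most $\nu/2$, then
$$|\det(A_0+A_1)|\leq(2\nu\Lambda)^\nu\epsilon^{\nu/2}.$$
\end{lemma}

\begin{proof}
Expand by multilinearity in the columns. Among the $2^\nu$ terms, those with more than $\nu/2$ columns from $A_0$ vanish. Each of the others is at most $\nu!\Lambda^\nu\epsilon^{\nu/2}$.
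\end{proof}

\section{Contact of algebraic curves with the leaves}

Let $b$ be a branch of a curve at a point $p\in X^0(\C)$. We denote by $m_b$ its multiplicity and by $c_b=\min_i\ord_b(y_i)$ its order of contact with the plaque. Then $\ord_b(\fa_{p,k})=\min(km_b,c_b)$. Given a set $\Sigma$ of $q\geq1$ points of $X^0(\C)$ and a curve $\Gamma$, we put
$$\kappa_k(\Gamma)=\sum_{p\in\Sigma}\ \sum_{b\text{ branch of }\Gamma\text{ at }p}\min(km_b,c_b).$$

\begin{theorem}\label{curves}
If the integer $B$ is large enough in terms of $X$ and $\cF$, the following holds. Let $\lambda\geq1$ and $k\geq(Bq\lambda^N)^{3^N}$ be integers. Then every curve $\Gamma$ which meets $X^0$ and is not tangent satisfies
$$\kappa_k(\Gamma)\leq\frac{k}{\lambda}\deg\Gamma.$$
\end{theorem}

The proof needs two lemmas. The first one settles the case of curves of small degree.

\begin{lemma}\label{onecurve}
There is an integer $B_1$, depending only on $X$ and $\cF$, with the following property. If a curve $\Gamma$ of degree $\delta$ passes through $p\in X^0(\C)$ and is not tangent, then its branches at $p$ satisfy $\sum_bc_b\leq B_1\delta^2$.
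\end{lemma}

\begin{proof}
Let $\cN\subset\Omega^1_X$ be the coherent sheaf of the forms which vanish on $\cF$. Choose $a\geq0$ such that $\cN(a)$ is globally generated. Since $\Gamma$ is not tangent, some global section $\omega$ of $\cN(a)$ has a non zero pull back to the normalization of $\Gamma$. If $g$ is the genus, this pull back has $2g-2+a\delta$ zeros, and $2g-2\leq\delta^2-3\delta$.

Near $p$ the form $\omega$ is a holomorphic combination of the $dy_i$. Its order on a branch $b$ is therefore at least $c_b-1$. There are at most $\delta$ branches at $p$, so $B_1=a+1$ works.
\end{proof}

The second lemma bounds the size of the intersection of a plaque with a subvariety, which may be singular at the point.

\begin{lemma}\label{norm}
Let $Z$ be a subvariety of dimension $n\geq1$ and degree $\delta$ which passes through $p\in X^0(\C)$ and is not tangent. Let $\pi:Z\to\bP^n$ be a finite linear projection. Then there is a non zero holomorphic germ $g$ at $\pi(p)$, of multiplicity at most $B_1\delta^2$, such that $\pi^*g$ belongs to the ideal generated by the $y_i$ in the analytic local ring of $Z$ at $p$.
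\end{lemma}

\begin{proof}
Choose a small neighbourhood $Z_p$ of $p$ in $Z$ which $\pi$ maps as a finite branched covering onto a ball $V$, with $p$ the only point over $\pi(p)$. By Fact \ref{tangent}, no branch of $Z_p$ lies in the plaque. Hence $\pi(Z_p\cap\{y=0\})$ is a proper analytic subset of $V$. Choose a line $L$ through $\pi(p)$ whose germ lies neither in this subset nor in the branch locus. If $n=1$, then $L=\bP^1$.

The linear section $\pi^{-1}(L)$ is a union of curves whose degrees add up to at most $\delta$. None of its branches at $p$ lies in the plaque, so none of its components through $p$ is tangent. By Lemma \ref{onecurve}, its branches at $p$ satisfy $\sum_bc_b\leq B_1\delta^2$.

Let $\eta$ be a linear combination of the $y_i$ such that $\ord_b\eta=c_b$ for each of these finitely many branches. For $a\in V$ outside the branch locus, consider the polynomial
$$\chi_a(\zeta)=\prod_{z\in Z_p,\ \pi(z)=a}\bigl(\zeta-\eta(z)\bigr).$$
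Its coefficients extend holomorphically to $V$. Let $g(a)=\chi_a(0)$. The identity $\chi_{\pi(z)}(\eta(z))=0$ shows that $\pi^*g$ is a multiple of $\eta$. Finally, the order of $g|_L$ at $\pi(p)$ is $\sum_b\ord_b\eta\leq B_1\delta^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Take $B\geq\max(N!B_1,\deg X)$ and put $\Theta=Bq\lambda^N$. Suppose that $\Gamma$ violates the inequality. The quotient $\kappa_j(\Gamma)/j$ does not increase with $j$, so
\begin{equation}\label{violation}
\kappa_j(\Gamma)>\frac{j}{\lambda}\deg\Gamma\qquad\text{for every }1\leq j\leq k.
\end{equation}
We construct, for $i=0,\dots,N$, a subvariety $Z_i\supset\Gamma$ of codimension $i$ with
$$\deg Z_i\leq\Theta^{(3^{i+1}-1)/2}.$$
For $i=N$ this is absurd. We start with $Z_0=X_\C$.

Suppose that $Z=Z_i$ is given, with $i<N$. Let $\delta$ be its degree and $n=N-i$ its dimension. It is not tangent, because it contains $\Gamma$. Put
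$$\ell=Bq\lambda^{N-1}\delta^2,\qquad j=\lambda\ell=\Theta\delta^2\leq\Theta^{3^{i+1}}\leq k.$$
Fix a finite linear projection $\pi:Z\to\bP^n$. For $p\in\Sigma\cap Z$, let $g_p$ be the germ given by Lemma \ref{norm}. By Weierstrass division, the ideal $(g_p)+\fm_{\pi(p)}^j$ has colength at most $B_1\delta^2j^{n-1}$. Now
$$qB_1\delta^2j^{n-1}\leq\frac{\ell^n}{N!}<\binom{\ell+n}{n}.$$
So there is a non zero form $Q$ of degree $\ell$ on $\bP^n$ which belongs to all these ideals.

On a branch $b$ of $\Gamma$ at $p\in\Sigma$ we have $\ord_b\pi^*g_p\geq c_b$, and hence $\ord_b\pi^*Q\geq\min(jm_b,c_b)$. By \eqref{violation}, the form $\pi^*Q$ has more than $\ell\deg\Gamma$ zeros on the normalization of $\Gamma$. Therefore it vanishes on $\Gamma$. It does not vanish on $Z$, since $\pi$ is surjective.

Let $Z_{i+1}$ be a component of $Z\cap\{\pi^*Q=0\}$ which contains $\Gamma$. Its degree is at most $\delta\ell\leq\Theta\delta^3\leq\Theta^{(3^{i+2}-1)/2}$, as required.
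\end{proof}

\section{Interpolation along the leaves}

\begin{definition}
Let $\lambda\geq1$ be an integer. A finite set $\Sigma\subset X^0(\C)$ is \emph{$\lambda$--admissible} if one of the following holds:

a) $\Sigma$ does not meet $\Alg(\cF)$;

b) $\lambda=1$ and no tangent curve contains two distinct points of $\Sigma$.
\end{definition}

Let $H$ be a hyperplane section of $X$. From now on $B$ is a fixed integer for which Theorem \ref{curves} holds, $BH-K_X$ is ample, and every section of $\cO_X(d)$ with $d\geq B$ comes from a form.

\begin{theorem}\label{interp}
Let $\Sigma$ be a $\lambda$--admissible set of $q\geq1$ points. If $k\geq(Bq\lambda^N)^{3^N}$ and $d\geq Nk/\lambda+B$, then the map
$$H^0(X_\C,\cO(d))\longrightarrow\bigoplus_{p\in\Sigma}\cO(d)\otimes\cO/\fa_{p,k}$$
is surjective.
\end{theorem}

\begin{proof}
Put $\fa=\bigcap_{p\in\Sigma}\fa_{p,k}$. Let $\varpi:X'\to X_\C$ be a log resolution of $\fa$ which is an isomorphism outside $\Sigma$, and write $\fa\cO_{X'}=\cO(-E)$. We claim that
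$$L=\frac{k}{\lambda}\varpi^*H-E$$
is nef.

On a curve contracted by $\varpi$ the bundle $\cO(-E)$ is generated by local generators of $\fa$, so $L$ has non negative degree there. Any other curve is the strict transform of a curve $\Gamma$ of $X_\C$, and the degree of $L$ on it is $(k/\lambda)\deg\Gamma-\kappa_k(\Gamma)$. This is positive if $\Gamma$ misses $\Sigma$. It is non negative by Theorem \ref{curves} if $\Gamma$ meets $\Sigma$ and is not tangent. In the remaining case $\lambda=1$ and $\Gamma$ contains exactly one point $p$ of $\Sigma$. Then $\kappa_k(\Gamma)=k\operatorname{mult}_p\Gamma\leq k\deg\Gamma$. The claim is proved.

It follows that
$$\varpi^*(dH-K_X)-NE=NL+\varpi^*\bigl((d-Nk/\lambda)H-K_X\bigr)$$
is nef and big. By the Kawamata--Viehweg theorem,
$$H^1\bigl(X',\cO(K_{X'/X}-NE+d\,\varpi^*H)\bigr)=0.$$
The Leray spectral sequence injects $H^1(X_\C,\cJ(\fa^N)(d))$ into this group. So the sections of $\cO(d)$ map onto those of $\cO(d)\otimes\cO/\cJ(\fa^N)$. This sheaf is supported on the finite set $\Sigma$, and by Skoda's theorem $\cO(d)\otimes\cO/\fa$ is a quotient of it.
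\end{proof}

\section{A Liouville inequality for jets}

Fix a chart $\cU$, with the notation of \S\ref{charts}. If $S$ is a set of algebraic points, we denote by $\Sigma(S)$ the set of all their conjugates over $K$.

\begin{proposition}\label{liouville}
There is a constant $C$, depending only on $K$, $X$, $\cF$ and the chart, with the following property. Let $S\subset\cU$ be a set of $s\geq1$ algebraic points of degree at most $D$ and height at most $T$, where $D$ is an integer and $T\geq1$. Suppose that $\Sigma(S)$ is $\lambda$--admissible, and put
\begin{equation}\label{parameters}
k=(BDs\lambda^N)^{3^N},\qquad d=\frac{Nk}{\lambda}+B,\qquad\nu=s\binom{k+w-1}{w}.
\end{equation}
Then there are monomials $\varphi_1,\dots,\varphi_\nu$ of degree $d$ in $t$ such that the determinant
$$\Delta=\det\Bigl(\frac{\xi^\alpha\varphi_j(p)}{\alpha!}\Bigr),\qquad p\in S,\quad|\alpha|<k,\quad1\leq j\leq\nu,$$
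satisfies
\begin{equation}\label{lower}
\frac1\nu\log|\Delta|\geq-3D[K:\Q]\,k\,(\log k+CT).
\end{equation}
\end{proposition}

\begin{proof}
Put $\Sigma=\Sigma(S)$, $q=\Card\Sigma\leq Ds$ and $r=\binom{k+w-1}{w}$. Note that $\Sigma\subset\cU$, $q\leq k$ and $d\leq(N+1)k$. Theorem \ref{interp}, applied in degree $cd$, gives $qr$ monomials $\varphi_j$ of degree $d$ in $t$ such that
$$\Delta_\Sigma=\det\bigl(\xi^\alpha\varphi_j(p)\bigr)\neq0,\qquad p\in\Sigma,\quad|\alpha|<k,\quad1\leq j\leq qr.$$
The Galois group of $\overline K$ over $K$ permutes the rows. Hence $\Delta_\Sigma^2\in K$.

Write each $\xi_it_j$ as a fixed polynomial in $t$ with coefficients in $K$. Applying $\xi_i$ to a polynomial in $t$ of degree at most $a$ raises the degree by $O(1)$. It multiplies the $\ell^1$ norm of the coefficients by $O(a)$ at each infinite place. At a finite place it multiplies the Gauss norm by at most a constant, which is $1$ for almost all places. Consequently, at every place $v$, the entries of $\Delta_\Sigma$ satisfy
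\begin{equation}\label{entries}
\log^+|\xi^\alpha\varphi_j(p)|_v\leq\epsilon_vk\log k+\gamma_vk+C_1k\log^+|t(p)|_v.
\end{equation}
Here $\epsilon_v$ is $1$ at the infinite places and $0$ at the others, and the $\gamma_v$ are constants which depend only on the place of $K$ under $v$ and are almost all zero.

Since $\log(qr)=O(k)$, summing over the places gives
$$h(\Delta_\Sigma)\leq qrk(\log k+C_2T).$$
The classical Liouville inequality for $\Delta_\Sigma^2\in K^\times$ then yields
$$\log|\Delta_\Sigma|\geq-[K:\Q]\,qrk(\log k+C_2T).$$

We now expand $\Delta_\Sigma$ by Laplace's rule along the $\nu=sr$ rows attached to $S$. As $\Sigma$ is stable under conjugation over $K$, we have, for the usual absolute value,
$$\sum_{p\in\Sigma}\log^+|t(p)|\leq[K:\Q]\sum_{p\in\Sigma}h(t(p)).$$
By \eqref{entries}, the sum of the absolute values of the complementary minors is at most $\exp(qrk(\log k+C_3T))$. So one of the minors on the rows attached to $S$ has absolute value at least
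$$\exp\bigl(-2[K:\Q]\,qrk(\log k+C_4T)\bigr).$$
Divide its rows by $\alpha!\leq k^k$ and use $qr\leq D\nu$. This gives \eqref{lower}.
\end{proof}

\section{Algebraic points near a compact piece of a leaf}

\begin{theorem}\label{count}
Let $1\leq m\leq w$. Let $Z$ be an analytic subset of dimension at most $m$ of an open subset of a leaf, and let $Z_0\subset Z$ be compact. There is a constant $A$ with the following property. Let $D,T\geq1$, and let $S\subset X^0$ be a set of algebraic points of degree at most $D$ and height at most $T$ such that
$$\dist(p,Z_0)\leq\exp\bigl(-(2DT)^A\bigr)\qquad\text{for all }p\in S.$$
If $\Sigma(S)$ is $1$--admissible, then
$$\Card S\leq A\bigl(D(T+\log D)\bigr)^m.$$
\end{theorem}

A set $S$ which does not meet $\Alg(\cF)$ satisfies the last hypothesis, so this contains Theorem \ref{introcount}.

\begin{proof}
We may suppose that $D$ is an integer.

\emph{Reduction to a polydisk.} Around a point of $Z_0$ choose a chart, and complete its functions $x$ by first integrals $y$ to a system of holomorphic coordinates. By the local parametrization theorem, after a complex affine change we can write $x=(u,v)\in\C^m\times\C^{w-m}$ in such a way that the point is the origin and $Z$ is locally contained in
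$$\{y=0,\ W_1(u,v_1)=\dots=W_{w-m}(u,v_{w-m})=0\}.$$
Here the $W_i$ are Weierstrass polynomials, of degree at most $\delta$ say. We rescale $v$ and $y$, and then $u$. We may then suppose that the closed polydisk of radius $8$ lies in the chart and in the domain of the coordinates, and that for $|u|\leq8$ the $W_i$ are defined and have all their roots in the unit disk.

Finitely many of the pieces $\{|u|<1,\ y=0,\ W_i=0\}$ cover $Z_0$. It is therefore enough to bound the number of points of $S$ which are close to one of them. Below, $C$ denotes various constants which depend only on this piece and on its chart.

Let $A_1\geq1$ be a constant to be chosen, and put
$$s=\bigl\lceil(A_1D(T+\log D))^m\bigr\rceil.$$
Suppose that $s$ points of $S$ are at distance at most $\exp(-(2DT)^A)$ from the piece, and replace $S$ by the set of these points. Apply Proposition \ref{liouville} with $\lambda=1$, and put
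$$U=\Bigl\lfloor k\Bigl(\frac{s}{2\,w!\,\delta^{w-m}}\Bigr)^{1/m}\Bigr\rfloor.$$
The integer $U$ is at most a fixed power of $2DT$, with an exponent which depends on $A_1$. So, if $A$ is large in terms of $A_1$, each $p\in S$ lies in the polydisk and its coordinates differ by at most $2^{-U}$ from those of a point $p^*$ of the piece.

\emph{Upper bound for $\Delta$.} A linear change of $x$ acts on the Taylor coefficients of order $j$ through a $j$--th symmetric power. We may thus compute $\Delta$ in the coordinates $(u,v)$, at the cost of a factor $C^{\nu k}$.

Let $\varphi$ be one of the $\varphi_j$. It is bounded by $C^k$ on the polydisk of radius $8$. By Cauchy's inequalities, its Taylor coefficients at $p$ and at $p^*$ differ by at most $C^k2^{-U}$.

Divide $\varphi(u,v,0)$ successively by the $W_i^k$. The remainder is
$$\psi(u,v)=\int_{|\zeta_i|=8}\varphi(u,\zeta,0)\prod_{i=1}^{w-m}\Bigl(1-\frac{W_i(u,v_i)^k}{W_i(u,\zeta_i)^k}\Bigr)\frac{d\zeta_i}{2\pi\sqrt{-1}\,(\zeta_i-v_i)}.$$
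If $m=w$, we simply put $\psi(u)=\varphi(u,0)$. The function $\psi$ is a polynomial of degree less than $\delta k$ in each $v_i$, and it is bounded by $C^k$ for $|u|\leq8$, $|v|\leq2$. Since the $W_i$ vanish at $p^*$, the functions $\psi$ and $\varphi(u,v,0)$ have the same Taylor coefficients of order less than $k$ at $p^*$.

Let $\psi_0$ be the sum of the terms of degree less than $U$ in the expansion of $\psi$ in powers of $u$. Then $|\psi-\psi_0|\leq C^k2^{-U}$ for $|u|,|v|\leq2$. Moreover $\psi_0$ belongs to a space which does not depend on $\varphi$ and has dimension at most
$$U^m(\delta k)^{w-m}\leq\frac{sk^w}{2\,w!}\leq\frac\nu2.$$
The matrix of $\Delta$ is therefore the sum of a matrix of rank at most $\nu/2$, with entries bounded by $C^k$, and of a matrix with entries bounded by $C^k2^{-U}$. As $\log\nu=O(k)$, Lemma \ref{det} gives
$$\frac1\nu\log|\Delta|\leq Ck-\frac{\log2}{2}\,U.$$

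\emph{Conclusion.} Comparing with \eqref{lower}, we obtain $s^{1/m}\leq CD(T+\log k)$. By \eqref{parameters} we have $\log k\leq C(T+\log D+\log A_1)$. Hence $A_1\leq C(1+\log A_1)$. This is false if $A_1$ is large enough.
\end{proof}

\section{Leaves of finite order}\label{secfinite}

Let $Y$ be a smooth irreducible closed algebraic subvariety of a complex affine space, of dimension $n\geq w$ and degree $\delta$.

\begin{definition}\label{order}
Let $\rho\geq1$. A \emph{map of order at most $\rho$} from $Y$ to $X$ is a meromorphic map $f=[f_0:\dots:f_M]$ with values in $X$, given by holomorphic functions on $Y$ with $\log^+|f_i(z)|\ll(1+|z|)^\rho$. A point $z\in Y$ is \emph{regular} if the $f_i$ do not all vanish at $z$, and $f$ restricts to a submersion from a neighbourhood of $z$ onto an open subset of a leaf of $\cF$.
\end{definition}

\begin{theorem}\label{finite}
Let $f$ be a map of order at most $\rho$ from $Y$ to $X$, let $D$ be a positive integer, and put
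$$A=2\,n!\,\delta\,\bigl(8N3^N\rho D[K:\Q]\bigr)^n.$$
At most $A$ algebraic points of degree at most $D$ outside $\Alg(\cF)$ are images of regular points. If $n=w$, each of them is the image of at most $A$ regular points.
\end{theorem}

We use the following lemma, whose proof is given afterwards. For $Y=\C^n$ it is Taylor's formula.

\begin{lemma}\label{taylor}
For every finite subset of $Y$ there are a bounded open neighbourhood $\Omega$ of it, a constant $C$, and spaces $E_U$ of holomorphic functions on $\Omega$, with $\dim E_U\leq\delta U^n$ for $U\geq1$, such that the following holds. If $F$ is holomorphic on $Y$ and $R\geq C$, then some $F_0\in E_U$ satisfies
$$\sup_\Omega|F-F_0|\leq R^C\Bigl(\frac CR\Bigr)^U\max_{z\in Y,\ |z|\leq R}|F(z)|.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $S$ be a set of $s\geq1$ points as in the statement. Suppose that each $p\in S$ has $\mu$ distinct regular preimages $z_{p,1},\dots,z_{p,\mu}$, where $\mu=1$ if $n>w$. Both assertions follow if we prove that $s\mu\leq A$.

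Fix a chart which contains $S$. The set $\Sigma(S)$ does not meet $\Alg(\cF)$, so Proposition \ref{liouville} applies for every $\lambda$. We let $\lambda$ tend to infinity. The constants $C$ and the implied constants below may depend on everything except $\lambda$. Put $R=\lambda^{1/\rho}$. By \eqref{parameters},
\begin{equation}\label{scales}
dR^\rho=O(k),\qquad\log k=N3^N\rho\log R+O(1).
\end{equation}

\emph{A larger determinant.} Choose linear forms $u=(u_1,\dots,u_{n-w})$ such that $(x\circ f,u)$ is a system of local coordinates on $Y$ at each $z_{p,i}$. Choose polynomials $l_1,\dots,l_\mu$ such that $l_i(z_{p,i'})$ is $1$ if $i=i'$ and $0$ otherwise. If $\mu=1$ we take $l_1=1$. The functions
$$G_j=\sigma(f_0,\dots,f_M)^d\cdot(\varphi_j\circ f)$$
are monomials of degree $cd$ in the $f_i$, so they are holomorphic on $Y$.

Let $\Delta'$ be the determinant whose columns correspond to the functions
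$$F=l_i\,u^\beta\,G_j,\qquad1\leq i\leq\mu,\quad|\beta|<k,\quad1\leq j\leq\nu,$$
and whose rows are their Taylor coefficients at the points $z_{p,i'}$, in the coordinates $(x\circ f,u)$, with indices $(\alpha,\beta')$ such that $|\alpha|<k$ and $|\beta'|<k$. Let $r'$ be the number of the indices $\beta$; it is $1$ if $n=w$. The size of $\Delta'$ is
$$\nu'=\mu r'\nu\geq\frac{s\mu\,k^n}{n!}.$$
We claim that
\begin{equation}\label{compare}
\frac1{\nu'}\log|\Delta'|=\frac1\nu\log|\Delta|+O(k).
\end{equation}

Multiplication by the unit $\sigma(f_0,\dots,f_M)^d$ acts on the jets at each point by a triangular matrix, whose diagonal entries are the value of this unit. So we may replace $G_j$ by $\varphi_j\circ f$, which changes $\log|\Delta'|$ by $O(\nu'k)$. We check that $\Delta'$ then becomes $\pm\Delta^{\mu r'}$.

Suppose first that $\mu=1$. Near $z_{p,1}$ the function $\varphi_j\circ f$ depends only on $x\circ f$. So the entries are
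$$\frac{\xi^\alpha\varphi_j(p)}{\alpha!}\cdot\binom{\beta}{\beta'}u(z_{p,1})^{\beta-\beta'}.$$
For each $p$, the second factor is a unipotent matrix in $(\beta',\beta)$. Row operations of determinant one thus turn our matrix into the direct sum of $r'$ copies of the matrix of $\Delta$.

Suppose now that $n=w$. Let $J=\bigoplus_{p\in S}\cO/\fa_{p,k}$. Composition with $f$ identifies the space of the jets at the points $z_{p,i'}$ with $J^\mu$. Our matrix is the direct sum of $\mu$ copies of the matrix of $\Delta$, followed by the $J$--linear endomorphism of $J^\mu$ whose entries are the jets of the $l_i$. This endomorphism is the identity modulo the nilradical of $J$. It is therefore unipotent, and \eqref{compare} is proved.

\emph{Upper bound for $\Delta'$.} By \eqref{scales}, each function $F$ satisfies $|F|\leq C^kR^k$ for $|z|\leq R$. Put
$$\tau=\Bigl(\frac{s\mu}{2\,n!\,\delta}\Bigr)^{1/n},\qquad U=\lfloor\tau k\rfloor,$$
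and apply Lemma \ref{taylor} to the set of the $z_{p,i}$. We have $\dim E_U\leq\nu'/2$. On $\Omega$, each $F$ is the sum of an element of $E_U$ bounded by $C^kR^k$ and of a function bounded by $C^kR^{k-U}$. By Cauchy's inequalities the same bounds hold, with another $C$, for the Taylor coefficients which occur in $\Delta'$. Lemma \ref{det} gives
$$\frac1{\nu'}\log|\Delta'|\leq\Bigl(1-\frac\tau2\Bigr)k\log R+O(k).$$

\emph{Conclusion.} By \eqref{lower}, \eqref{scales} and \eqref{compare},
$$\frac1{\nu'}\log|\Delta'|\geq-3N3^N\rho D[K:\Q]\,k\log R-O(k).$$
Divide by $k\log R$ and let $\lambda$ tend to infinity. We find
$$\tau\leq2+6N3^N\rho D[K:\Q]\leq8N3^N\rho D[K:\Q],$$
that is, $s\mu\leq A$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{taylor}]
Let $\pi:Y\to\C^n$ be a general linear projection. It is finite of degree $\delta$, and $|z|\ll1+|\pi(z)|$ on $Y$. By Bertini's theorem, the fibres through the given points consist of $\delta$ distinct points. Let $\theta$ be a linear form which is injective on each of these fibres.

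The traces $F_j=\pi_*(\theta^jF)$, for $0\leq j<\delta$, are entire functions on $\C^n$. For a suitable $C_1$ and large $R$, they are bounded by $C_1R^\delta\max_{|z|\leq R}|F|$ on the polydisk of radius $R/C_1$. Inverting a Vandermonde matrix, we find a neighbourhood $\Omega$ of the given points and bounded holomorphic functions $b_j$ on it, independent of $F$, such that
$$F=\sum_{j<\delta}b_j\cdot(F_j\circ\pi)\qquad\text{on }\Omega.$$
Let $E_U$ be spanned by the $b_j\pi^\gamma$ with $|\gamma|<U$. We obtain the required approximation by replacing each $F_j$ by its Taylor polynomial of degree less than $U$ at the origin.
\end{proof}

\begin{remark}
The exponent of $\rho$ in Theorem \ref{introfinite} cannot be lowered. Let $\rho$ be an integer and $P(z)=z(z-1)\cdots(z-\rho+1)$. The fields $\partial/\partial z_i+P'(z_i)y_i\,\partial/\partial y_i$, for $1\leq i\leq w$, define a foliation of $\C^{2w}$. Its leaf $y_i=\exp P(z_i)$ has order $\rho$. It contains no algebraic curve, and it contains $\rho^w$ rational points.
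\end{remark}

\section{Some applications to analytic disks and to transcendence}

We begin with the counting problem of \cite{G1}.

\begin{corollary}\label{disk}
Let $f:\Delta_1\to X^0(\C)$ be a non constant analytic map tangent to $\cF$, and let $r<1$. For $D,T\geq1$, the number of $z$ with $|z|<r$ such that $f(z)$ is an algebraic point outside $\Alg(\cF)$, of degree at most $D$ and height at most $T$, is $O(D(T+\log D))$.

If $\cF$ has rank one and the image of $f$ is not contained in an algebraic curve, then this image does not meet $\Alg(\cF)$, and $C_r(f,T)=O(T)$.
\end{corollary}

\begin{proof}
Near each point of the closed disk of radius $r$, the map $f$ is a finite map onto a germ of analytic curve in a plaque. The first assertion follows from Theorem \ref{count} with $m=1$, by compactness. In rank one, a tangent curve through $f(z)$ contains the plaque of $f(z)$, and hence the whole image of $f$.
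\end{proof}

For instance, let $g$ be a transcendental solution of a differential equation $g'=P(z,g)$, where $P$ is a polynomial with algebraic coefficients. Then every compact piece of the graph of $g$ contains $O(\log H)$ rational points of multiplicative height at most $H$.

On a compact piece we can also describe the rational points which lie in $\Alg(\cF)$.

\begin{corollary}
Let $Z_0$ be as in Theorem \ref{count} and $T\geq1$. Among the $K$--rational points of $Z_0$ of height at most $T$, one can choose at most $AT^m$ so that each of the others is joined to a chosen one by an irreducible algebraic curve tangent to $\cF$.
\end{corollary}

\begin{proof}
Take a maximal $1$--admissible set of such points, and apply Theorem \ref{count} with $D=1$.
\end{proof}

Here is Theorem \ref{finite} in the setting of Bombieri's theorem.

\begin{corollary}\label{bombieri}
Let $a_0\neq0,a_1,\dots,a_l$ be entire functions of finite order on $\C^n$, and put $g=(a_1/a_0,\dots,a_l/a_0)$. Suppose that the ring $K[g]$ is stable under the partial derivatives. Then only finitely many $z\in\C^n$ satisfy the following conditions:

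a) $a_0(z)\neq0$, $g(z)\in K^l$, and $dg(z)$ is injective;

b) no germ of analytic curve at $z$ is mapped by $g$ into an algebraic curve.
\end{corollary}

\begin{proof}
Suppose that such a $z$ exists, and let $V=\Spec K[g]$. The partial derivatives define commuting vector fields on $V$, whose local flows preserve the singular locus. If $g(z)$ were singular, a non zero element of $K[g]$ would vanish near $z$, which is impossible. So $g(z)$ is a smooth rational point, and $V$ is geometrically irreducible. By a) and b), $\dim V>n$.

Let $X^0$ be the open subset of the smooth locus of $V$ where the fields are independent, let $\cF$ be their span, and let $X$ be a smooth projective compactification of $X^0$. By b), $g(z)\notin\Alg(\cF)$.

Given finitely many points $z$, we can write the map $X^0\to\bP^M$ by means of polynomials which have no common zero at the points $g(z)$. Clearing the denominator $a_0$, we get a map for which these $z$ are regular, and whose order is bounded in terms of the $a_i$ alone. Theorem \ref{finite} bounds their number.
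\end{proof}

Finally we recover the theorem of W\"ustholz \cite{Wu}, and with it that of Baker. No multiplicity estimate on algebraic groups enters the proof.

\begin{corollary}[W\"ustholz]\label{ast}
Let $G$ be a connected commutative algebraic group over $\overline\Q$, and let $W$ be a $\overline\Q$--subspace of $\Lie G$. Suppose that $u\in W_\C$ and $\exp(u)\in G(\overline\Q)$. Then there is an algebraic subgroup $G'$ over $\overline\Q$ with $u\in\Lie G'_\C\subset W_\C$.
\end{corollary}

\begin{proof}
The largest connected algebraic subgroup $G'$ of $G_\C$ with Lie algebra in $W_\C$ is stable under the automorphisms of $\C$ over $\overline\Q$, so it is defined over $\overline\Q$. Passing to the quotient, we may suppose that $G'=0$, and we have to show that $u=0$. We may also suppose that $W\neq0$, and that $G$, $W$ and $\exp(u)$ are defined over $K$.

Let $\cF$ be the invariant foliation defined by $W$ on $X^0=G$. Suppose that $\Gamma\subset G$ is a tangent curve. The differences of its points generate a non trivial connected algebraic subgroup, which is the image of some power $\Gamma^{2l}$ under the map $\sum(a_i-b_i)$. An invariant one form which vanishes on $W$ vanishes on $\Gamma$, and therefore on this subgroup. This contradicts $G'=0$. Hence $\Alg(\cF)$ is empty.

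By \cite{Se}, after a finite extension of $K$, the group $G$ has a smooth projective compactification in which the exponential map is given by entire functions of order at most $2$ without common zeros. Apply Theorem \ref{finite} to the restriction of this map to $Y=W_\C$. It shows that only finitely many $z\in W_\C$ satisfy $\exp(z)\in G(K)$. All the elements of $\Z u$ do, so $u=0$.
\end{proof}

\end{document}
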